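\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Minkowski and Michael-Simon inequalities]{Minkowski and Michael-Simon inequalities in\\ Cartan-Hadamard manifolds of dimension at most seven}
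\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Minkowski's sharp inequality between the total mean curvature and the area of convex hypersurfaces in Cartan-Hadamard manifolds of dimension $4\leq n\leq 7$, and characterize the case of equality. The main step is an Alexandrov-Bakelman-Pucci estimate with the Euclidean constant for $n\leq7$. It also gives the sharp Michael-Simon inequality in codimensions one and two, and hence the Euclidean isoperimetric inequality for minimal hypersurfaces of these spaces.
\end{abstract}

\maketitle

\section{Introduction}
Let $M^n$ be a \emph{Cartan-Hadamard manifold}, that is, a Riemannian manifold which is complete, simply connected, and nonpositively curved. A \emph{convex body} in $M$ is a compact convex set with interior points, and its boundary $\Gamma$ is a \emph{convex hypersurface}. If $\Gamma$ is smooth, with shape operator $A\geq0$, its \emph{total mean curvature} is $\M(\Gamma):=\int_\Gamma\tr A$. We write $|\cdot|$ for volume, and $\S^{n-1}$, $B^n$ for the Euclidean unit sphere and ball. Our main result is the following.

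\begin{theorem}\label{thm:main}
Let $M^n$ be a Cartan-Hadamard manifold with $4\leq n\leq7$. Then every smooth convex hypersurface $\Gamma\subset M$ satisfies
\be\label{eq:Mink}
\M(\Gamma)\geq (n-1)\,|\S^{n-1}|^{\frac1{n-1}}\,|\Gamma|^{\frac{n-2}{n-1}},
\ee
with equality if and only if $\Gamma$ bounds a domain isometric to a Euclidean ball.
\end{theorem}

The proof rests on a sharp form of the Alexandrov-Bakelman-Pucci (ABP) estimate. For a continuous function $\psi$ on a compact set $X\subset M$, define the \emph{contact set}
\[
\C:=\big\{(x,V)\in TM\mid x\in X,\ \psi(y)\geq\psi(x)+\langle V,\log_xy\rangle\text{ for all }y\in X\big\},
\]
where $\log_x:=\exp_x^{-1}$. This set is $n$-rectifiable; see Section \ref{sec:abp}. Its \emph{Monge-Amp\`ere measure} is $\MA:=|DV_1\wedge\dots\wedge DV_n|$, where $DV_i$ are the components of the covariant differential of $V$ in an orthonormal frame. Over interior points of $X$ where $\psi$ is smooth, $\MA$ is $\det(\nabla^2\psi)\,dx$.

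\begin{theorem}\label{thm:abp}
Let $M^n$ be a Cartan-Hadamard manifold with $2\leq n\leq7$. Then, for all $X$ and $\psi$ as above and every Borel function $\phi\geq0$,
\[
\int_\C\phi(|V|)\,d\MA\geq\int_{\R^n}\phi(|V|)\,dV.
\]
\end{theorem}

Equality holds when $M=\R^n$. If $X$ is a convex body bounded by $\Gamma$ and $\psi=0$, then the theorem reduces to the total curvature inequality
\be\label{eq:G}
\int_\Gamma\det A\geq|\S^{n-1}|.
\ee
Taking for $\psi$ the function used by Brendle \cite{brendle} in $\R^n$, we obtain

\begin{corollary}\label{cor:MS}
Let $n\leq7$, and $\Sigma^k\subset M^n$ be a compact submanifold, possibly with boundary, with mean curvature vector $H$. Suppose that $k\geq2$ and $n-k\in\{1,2\}$. Then, for every smooth function $\varphi>0$,
\[
\int_\Sigma\sqrt{|\nabla\varphi|^2+\varphi^2|H|^2}+\int_{\partial\Sigma}\varphi\geq k\,|B^k|^{\frac1k}\Big(\int_\Sigma\varphi^{\frac k{k-1}}\Big)^{\frac{k-1}k}.
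\]
In particular $|\partial\Sigma|^k\geq k^k|B^k|\,|\Sigma|^{k-1}$ if $\Sigma$ is minimal.
\end{corollary}

In $\R^n$, inequality \eqref{eq:Mink} is due to Minkowski for $n=3$, and is one of the Alexandrov-Fenchel inequalities in general \cite{schneider}. Ghomi and Spruck \cite{gs-mink} extended it to Cartan-Hadamard $3$-manifolds by harmonic mean curvature flow, and Hong \cite{hong} has refined their result. To our knowledge it was open in every dimension $n\geq4$. Nonsharp versions of \eqref{eq:Mink} and of Corollary \ref{cor:MS} follow from the work of Hoffman and Spruck \cite{hoffman-spruck}. The problem of establishing \eqref{eq:G} goes back to \cite{willmore-saleemi,bgs}. In the literature it has been settled for $n\leq3$, and under hypotheses on the curvature, such as large nullity \cite{ghomi-nullity}, pinching \cite{ghomi-pinched}, or constancy near $\Gamma$ \cite{ghomi-stav}.

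The Cartan-Hadamard conjecture on the isoperimetric inequality was proved recently, for $n\leq9$ by Chen, Ghomi and Wang \cite{cgw}, and in all dimensions by OpenAI \cite{openai1}; see also \cite{adnr}. Furthermore, \cite{openai2} gives the isoperimetric inequality for area minimizing submanifolds. The sharp Michael-Simon inequality of \cite{openai1} is quadratic in the mean curvature. It bounds $\int_\Gamma(\tr A)^2$ from below, and this bound follows from \eqref{eq:Mink} by the Cauchy-Schwarz inequality, but not conversely. The ABP method on manifolds is usually applied under a lower curvature bound \cite{cabre}, whereas none is assumed here.

As in \cite{ghomi-nullity}, we start from the Chern-Gauss-Bonnet theorem. There the terms with two or more curvature factors vanish by hypothesis, and here they have to be dominated. We apply the theorem, in the form of Mathai and Quillen \cite{mq}, to the subdifferential of a convex function $u\leq\psi$ (Section \ref{sec:gbc}). Brouwer's theorem provides a function $u$ for which the Monge-Amp\`ere term balances half of the term linear in the curvature, on each face of the subdifferential (Section \ref{sec:balance}). When $n\leq7$, the other half dominates the remaining terms (Section \ref{sec:faces}). This yields Theorem \ref{thm:abp} (Section \ref{sec:abp}). Finally we minimize the deficit in \eqref{eq:Mink} among convex subsets of a given body, and apply \eqref{eq:G} to the minimizer (Section \ref{sec:mink}). This last step is modeled on Kleiner's approach to the isoperimetric inequality \cite{kleiner,gs-total}.

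\section{The Chern-Gauss-Bonnet Theorem for Convex Functions}\label{sec:gbc}
Let $e_i$ be a positively oriented local orthonormal frame, with coframe $\theta_i$ and curvature forms $\Omega_{ij}:=\langle R(\cdot,\cdot)e_j,e_i\rangle$. For $I\subset\{1,\dots,n\}$, let $\epsilon_I$ be the sign of the shuffle $(I,I^c)$, and $\Omega_I:=(\Omega_{ij})_{i,j\in I}$. The $n$-forms
\[
\Theta_k:=\sum_{|I|=2k}\epsilon_I\Pf(\Omega_I)\wedge DV_{I^c},\qquad
\Xi_k:=\sum_{|I|=n-k}\epsilon_I\,\theta_I\wedge DV_{I^c}
\]
on $TM$ do not depend on the frame. Set
\[
\tau:=(1-|V|^2)/2.
\]
The form $e^\tau\sum\Theta_k$ is closed \cite{mq}. Replacing $V$ by $tV$ and comparing powers of $t$ gives $d\tau\wedge\Theta_0=0$ and $d\Theta_k=-d\tau\wedge\Theta_{k+1}$. So $\sum f_k(\tau)\Theta_k$ is closed whenever $f_k'=f_{k-1}$.

Fix a small $\eta>0$, and a smooth function $f=f_0\geq0$ with support in $[-\eta,0]$ and integral $1$. Let $f_k$ be its successive primitives which vanish on $(-\infty,-\eta]$. Then $f_1\geq0$, $f_1=1$ on $[0,\infty)$, and for $\tau\leq1/2$ we have $f_2=\tau_++O(\eta)$ and $f_3=\tau_+^2/2+O(\eta)$. We abbreviate $f_k(\tau)$ to $f_k$.

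Let $B\subset M$ be a closed geodesic ball, identified with a Euclidean ball by normal coordinates $x$. Let $u$ be a convex $3$-Lipschitz function on $B$, extended by $\infty$. Its subdifferential is
\[
\Lambda:=\big\{(x,V)\mid x\in B,\ u(y)\geq u(x)+\langle V,\log_xy\rangle\text{ for all }y\in B\big\}.
\]
We call the fiber $\Phi_x$ of $\Lambda$ over $x$ a \emph{face}. It is a closed convex set, which is compact unless $x\in\partial B$. In that case its recession cone is the outward normal ray.

Let $p$ denote the coordinates of the covector dual to $V$. There is a constant $\kappa$, depending only on $B$, such that $\tilde u:=u+\kappa|x|^2/2$ is convex in the Euclidean sense. Thus $z:=p+(\kappa+1)x$ is a bi-Lipschitz map $\Lambda\to\R^n$. We orient $\Lambda$ by $z$, and let $\lambda:=dz$ be the corresponding Lebesgue measure. If $u_i\to u$ uniformly, then the inverses of these maps converge locally uniformly, with uniform Lipschitz bounds. By the weak continuity of minors, \emph{the integral over $\Lambda$ of a compactly supported continuous form depends continuously on $u$}. Moreover, the measure which such a form induces on $\Lambda$ has mass bounded independently of $u$.

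Let $\mu_k$ be the signed measure induced on $\Lambda$ by $(-1)^k\Theta_k$. The proper homotopy $(sx(z),p(z))$, $0\leq s\leq1$, deforms $\Lambda$ to a map of degree one onto the fiber over $0$. Since $n\leq7$, Stokes' theorem gives
\be\label{eq:GBC}
\int_\Lambda\big(f\mu_0-f_1\mu_1+f_2\mu_2-f_3\mu_3\big)=\int_{\R^n}f\,dV\geq|\S^{n-1}|.
\ee

To compute $\mu_k$, define for $(x,V)\in\Lambda$ and $y\in T_xM$
\[
U_V(y):=\liminf_{s\downarrow0,\ y'\to y}\frac2{s^2}\Big(u(\exp_xsy')-u(x)-s\langle V,y'\rangle\Big)\in[0,\infty].
\]
This is a concave function of $V\in\Phi_x$, being a lower limit of affine ones. The convex conjugate $\Psi$ of $\tilde u+|x|^2/2$ is $C^{1,1}$, and $\nabla\Psi(z)=x$. Wherever $\Psi$ is twice differentiable, the second difference quotients of its conjugate epi-converge \cite{rock2}. So at $\lambda$-almost every point there is a subspace $T\subset T_xM$ such that $U_V$ is a quadratic form $U\geq0$ on $T$, and is infinite off $T$. The tangent plane of $\Lambda$ is then
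\[
\big\{(\theta,DV)=(y,Uy+w)\mid y\in T,\ w\perp T\big\}.
\]
Let $d:=\dim T$. This plane is a limit of graphs of nonnegative operators, so $\varpi:=\Xi_{n-d}$ is positive on it. Evaluating $\Theta_k$ we find that
\be\label{eq:mu}
\mu_0=\det U\,\varpi,\qquad\text{and}\qquad\mu_k=S_k(U)\,\mu_0\quad\text{if }U>0.
\ee
Here $S_k(U):=(-1)^k\sum_{|I|=2k}\Pf(\Omega_I)(e_I)$ is computed from $R|_T$ in a basis of $T$ which is orthonormal for $U$. In that basis $S_1=-\Sc/2$ and $8S_2=|R|^2-4|\Ric|^2+\Sc^2$. Each summand of $S_1$ is nonnegative. So is each summand of $S_2$, by Milnor's theorem on the Gauss-Bonnet integrand in dimension four \cite{chern}. By continuity $\mu_1,\mu_2\geq0$ also where $U$ is degenerate.

\begin{lemma}\label{lem:algebra}
Let $d\geq4$, and $c_d:=\frac56(1-\frac2d)$, so that $c_4=\frac5{12}$, $c_5=\frac12$, $c_6=\frac59$.
\begin{enumerate}
\item $S_2\leq c_dS_1^2$. If $d=6$, then $-S_3\leq S_1S_2/9$.
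\item If $S_2\not\equiv0$, then $S_1^{-1/2}$ and $S_2^{-1/4}$ are increasing concave functions of $U>0$. For $d=5,6$, the function $S_2(U)\det U$ is increasing, superadditive, and homogeneous of degree $d-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $R$, $R'$ be algebraic curvature tensors on $\R^d$ with nonnegative sectional curvature, and $J_y$, $J'_y\geq0$ be their Jacobi operators. For a standard Gaussian vector $y$, the Bianchi identity gives
\[
\mathbf E\tr(J_yJ'_y)=\langle\Ric,\Ric'\rangle+\tfrac32\langle R,R'\rangle,\qquad
\mathbf E(\tr J_y)^2=\Sc^2+2|\Ric|^2.
\]
We apply this with $R$ the negative of our tensor. Since $\tr J_y^2\leq(\tr J_y)^2$, we have $\frac32|R|^2\leq\Sc^2+|\Ric|^2$. Hence $8S_2\leq\frac53\Sc^2-\frac{10}3|\Ric|^2\leq\frac53(1-\frac2d)\Sc^2$, which is the first claim.

For $d=6$, let $R'$ be the Hodge dual of the double form $R\wedge R/2$. It is an algebraic curvature tensor \cite{kulkarni}. Its sectional curvature on a plane is the Gauss-Bonnet integrand of $R$ on the orthogonal $4$-space, and so is nonnegative. Furthermore $\tr\Ric'=2S_2$, and $\langle R,R'\rangle=12S_3$. Since $\Ric\leq S_1$, we obtain $0\leq\mathbf E\tr(J_yJ'_y)\leq2S_1S_2+18S_3$.

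(2) Any two positive forms are diagonal in a common basis. If $u_i$ are the entries of $U$ in that basis, then $S_k=\sum_{|I|=2k}c_I\prod_{i\in I}u_i^{-1}$, with $c_I\geq0$ for $k=1,2$. The claims follow, since geometric means and power means with negative exponent are increasing and concave.
\end{proof}

Next we disintegrate our measures over $x$. The theorem of Caravenna and Daneri \cite{cd} states that the conditional measures of Lebesgue measure on the sets where the gradient of a convex function is constant are equivalent to the Hausdorff measures of the corresponding dimension. Applied to $\Psi$, it gives $\lambda=\int\lambda_x\,d\pi(x)$, where $\lambda_x$ is equivalent to Lebesgue measure $dV$ on $\Phi_x$. We set $j:=\dim\Phi_x$.

\begin{lemma}\label{lem:poly}
For $\pi$-almost every $x$ the following hold on the relative interior of $\Phi_x$.
\begin{enumerate}
\item The space $T$ is constant, $d+j\leq n$, and $U$ is a concave function of $V$.
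\item If one of the forms $\Theta_k$, $\Xi_k$ has $l$ factors $DV_i$, then its conditional measure is a polynomial of degree at most $l-j$ times $dV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the concavity of $U_V$, since the directions of the face are tangent to $\Lambda$ and hence orthogonal to $T$.

For (2) we may assume that $0<j<n$. Replace $p$ by $p+\kappa x$, so that $\Lambda$ is the graph of $\partial\tilde u$. The given form is a sum of terms $c(x)p^\beta dx_I\wedge dp_J$ with $|\beta|+|J|\leq l$. Split the coordinates as $x=(x',x'')$ and $p=(p',t)$, where $x'',t\in\R^j$, and fix a simplex $\Delta\subset\R^j$. Let $E$ be a compact set of points whose faces project injectively, by $p\mapsto t$, onto sets containing $\Delta$ in their interior. These faces have equations $p'=p_0(x)-L(x)^{\top}t$, and by Lusin's theorem we may take $p_0$ and $L$ continuous on $E$. Countably many such choices cover the relative interiors of almost all $j$-dimensional faces. So it suffices to consider $x\in E$ and $t\in\Delta$.

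Set $u_t(x'):=\min_{x''}(\tilde u(x',x'')-t\cdot x'')$. The graph of $\partial u_t$ is the projection of the slice of $\Lambda$ at $t$. For $x\in E$ the minimum is attained at $x''$ for all nearby values of $t$, and therefore only there. Hence $E$ projects injectively onto a set $E'$, on which $u_t$ is differentiable with gradient $p_0-L^\top t$. Write $t=\sum\alpha_it_i$, where $t_i$ are the vertices of $\Delta$. Then the subdifferentials of $u_t$ and $\sum\alpha_iu_{t_i}$ coincide over $E'$. So the forms $dx'_I\wedge dp'_J$ induce the same measures on $E'$ for these two functions. By mollification and weak continuity, these measures are polynomials in $\alpha$, and hence in $t$, of degree at most $|J|$.

Almost everywhere over $E$, the tangent plane of $\Lambda$ is Lagrangian and contains the directions of the face. So $dx''=L\,dx'$ on it. The forms $dx'$ and $dp'+L^\top dt$ annihilate the face. Hence our form is a sum of terms $c'(x,t)\,dx'_I\wedge dp'_J\wedge dt_1\wedge\dots\wedge dt_j$, where $c'$ is a polynomial in $t$ and $\deg c'+|J|\leq l-j$. The orientation of $\Lambda$ induces on the slices the orientation given by $(1+L^\top L)dx'+dp'$. It agrees with that given by $dx'+dp'$, since $(1+sL^\top L)dx'+dp'$ is injective on monotone planes for $0\leq s\leq1$. Now (2) follows from the coarea formula.
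\end{proof}

\section{Balanced Convex Functions}\label{sec:balance}
Let $X$ and $\psi$ be as in Theorem \ref{thm:abp}, and choose $B\supset X$. If $g$ is the metric of $M$ in normal coordinates, let $g_s(x):=g(sx)$ for $0\leq s\leq1$. These are Cartan-Hadamard metrics, $g_0$ is flat, and $B$ is a geodesic ball for each of them. Section \ref{sec:gbc} applies to $g_s$ with uniform constants. Define measures on $\Lambda$ by
\[
\varrho:=\tfrac12f_1\mu_1+\eta\,\tau_+\lambda,\qquad\sigma:=f\mu_0-\varrho.
\]
A \emph{test function} is a nonnegative convex function on the relative interior of a face $\Phi_x$, which is nonincreasing along the outward normal if $x\in\partial B$. Condition (1) below is of the same kind as the sweeping conditions in variational problems with a convexity constraint \cite{rochet-chone}.

\begin{proposition}\label{prop:balance}
If $\eta$ is small, then there exist $s\in[0,1]$ and a function $u$ on $B$, convex and $3$-Lipschitz for $g_s$, with the following properties.
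\begin{enumerate}
\item $\int\varphi\,d\varrho_x\leq\int\varphi f\,d\mu_{0,x}$ for $\pi$-almost every $x$ and all test functions $\varphi$.
\item $\sigma(\Lambda)\leq\int_\C f\,d\MA$, where the right side refers to the original metric.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the set of continuous functions $h(x,p)\geq0$ on $B\times\R^n$ which are convex in $p$, and such that $h(x,p+tx)$ is nonincreasing in $t$ when $x\in\partial B$. Choose a sequence $h_i$ which is dense in $\mathcal H$ for locally uniform convergence. Fix $N\in\mathbf N$ and a small $\epsilon>0$.

For $t\in[0,\infty)^N$ and $s\in[0,1]$, put $h:=\sum t_ih_i$. Let $u=u_{t,s}$ be the supremum of all functions $w$ on $B$ which are convex and $3$-Lipschitz for $g_s$, and satisfy
\[
w\leq\psi\ \text{ on }X,\qquad\epsilon w+h(x,dw)\leq1\ \text{ almost everywhere}.
\]
This class contains large negative constants. It is closed under maxima, and under uniform limits, even when $(t,s)$ varies. So $u$ belongs to the class, and is upper semicontinuous in $(t,s)$. If $q$ is a small positive multiple of $|x|^2$, then $(1-\delta)u+\delta q$ is uniformly convex with Lipschitz constant below $3$. After subtracting a constant which tends to $0$ with $\delta$, it belongs to the class for all nearby parameters. Hence $u_{t,s}$ depends continuously on $(t,s)$.

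Each face is the convex hull of limits of gradients, plus the normal ray if $x\in\partial B$ \cite[Thm. 25.6]{rock1}. Therefore
\be\label{eq:h}
h\leq1-\epsilon u\quad\text{on }\Lambda.
\ee
Let $\Lambda_0$ be the part of $\Lambda$ over $\{x\in X\mid u(x)=\psi(x)\}$. We claim that equality holds in \eqref{eq:h} almost everywhere on $\Lambda\setminus\Lambda_0$ with respect to $f\mu_0$. Otherwise, by \eqref{eq:mu}, it is strict at some point $(x,V)\notin\Lambda_0$ where $|V|<3$ and $U_V(y)\geq3c|y|^2$ for some $c>0$. Near $x$ we may then replace $u$ by its maximum with $u(x)+\langle V,\log_x\cdot\rangle+c\dist^2(x,\cdot)/2+\delta$. For small $\delta>0$ this gives a larger function in the class, which is a contradiction.

Now consider the continuous map $(t,s)\mapsto(t',s')$ given by
\[
t_i':=\frac1\epsilon\Big(-\int h_i\,d\sigma\Big)_+,\qquad s':=\Big(1+\max_X(u-\psi)\Big)_+.
\]
Its image is bounded, so it has a fixed point by Brouwer's theorem. There $\int h\,d\sigma=-\epsilon\sum t_i^2\leq0$. The oscillation of $1-\epsilon u$ is $O(\epsilon)$, and its minimum is at least $1-O(\epsilon)$. So \eqref{eq:h} and the claim give
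\be\label{eq:mass}
\int_{\Lambda\setminus\Lambda_0}f\mu_0\leq\big(1+O(\epsilon)\big)\varrho(\Lambda).
\ee
If $s<1$, then $\Lambda_0=\emptyset$. If $s=1$, then $\Lambda_0\subset\C$, and $\mu_0=\MA$ on $\Lambda_0$. In either case $\sigma(\Lambda)\leq\int_\C f\,d\MA+O(\epsilon)$.

If $s=0$, then $\mu_k=0$ for $k\geq1$, and \eqref{eq:GBC} and \eqref{eq:mass} yield $|\S^{n-1}|\leq O(\eta)$. This is false for small $\eta$. So $s>0$, which bounds $|u|$ independently of $N$ and $\epsilon$. Thus $t_ih_i\leq2$ on $\Lambda$ by \eqref{eq:h}. If $t_i>0$, it follows that $\epsilon t_i\leq\int h_i\,d\varrho\leq2\varrho(\Lambda)/t_i$. Hence $\int h_i\,d\sigma\geq-O(\sqrt\epsilon)$ for all $i\leq N$.

Let $N\to\infty$ and $\epsilon\to0$, and pass to a subsequence along which $s$ and $u$ converge. By weak continuity, the limit satisfies (2), and $\int h\,d\sigma\geq0$ for all $h\in\mathcal H$. We may multiply $h$ by any continuous nonnegative function of $x$. So for almost every $x$ we have $\int h_i\,d\sigma_x\geq0$ for all $i$, and then $\int h\,d\sigma_x\geq0$ for all $h\in\mathcal H$. A test function is an increasing limit of maxima of $0$ and finitely many of its supporting affine functions. Each such maximum extends to an element of $\mathcal H$: use a cutoff if $x\notin\partial B$, and otherwise replace each slope $\xi$ by $\xi-(\xi\cdot y)_+y/|x|^2$ at the point $y$. Monotone convergence now gives (1).
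\end{proof}

\section{Estimates on the Faces}\label{sec:faces}
Let $u$ be given by Proposition \ref{prop:balance}. For a face $\Phi=\Phi_x$ set
\[
F:=\Phi\cap\{\tau\geq0\},\qquad Z:=\Phi\cap\{\tau=0\}.
\]
Here $\mu_k$ denotes the density of the conditional measure on $\Phi$, and $a\lesssim b$ means that $a\leq(1+O(\sqrt\eta))b$, with an absolute constant.

\begin{proposition}\label{prop:faces}
For $\pi$-almost every $x$ with $\max_\Phi\tau\geq\sqrt\eta$,
\be\label{eq:faces}
\int_F\Big(\tau\mu_2-\frac{\tau^2}2\mu_3\Big)\lesssim\frac12\int_F\mu_1.
\ee
\end{proposition}

We begin with some reductions. The test function $1$ shows that $f\mu_0\neq0$ on $\Phi$. So $j\geq1$, and $U>0$ at some point. By concavity, $U>0$ on the whole relative interior.

Next let $\Phi'$ be the convex hull of $\Phi\cap\{-\eta\leq\tau\leq0\}$, plus the normal ray if $x\in\partial B$. The test function $\dist(\cdot,\Phi')$ vanishes on the support of $f\mu_0$, while $\varrho_x$ has positive density on $F$. So $F\subset\Phi'\subset\Phi$, and $\Phi$ has no extreme points where $\tau>0$. It follows that \emph{$F$ is the convex hull of $Z$}.

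If $S_2=0$, then $\mu_2=0$ and $\mu_3\geq0$ by Lemma \ref{lem:algebra}, and there is nothing to prove. So assume that $S_2>0$. Then $d\geq4$ and $d+j\leq7$. Write $S:=S_1(U)$ and $e:=\mu_2$. By Lemmas \ref{lem:algebra} and \ref{lem:poly}, $e$ is a polynomial of degree at most $3-j$, and
\be\label{eq:mu1}
\mu_1\geq\frac e{c_dS}.
\ee

Call an affine function $\alpha$ \emph{admissible} if it is nonincreasing along the recession cone of $\Phi$. This holds whenever $\alpha$ is bounded above on $\Phi$. The function $S_2^{-1/4}$ is concave and positive, and therefore nondecreasing along that cone. Since $a^5/b^4$ is convex for $a\geq0$, $b>0$, it follows that $\alpha_+^kS_2$ is a test function for admissible $\alpha$ and $k\geq5$. So
\be\label{eq:test}
\int_F\alpha_+^k\,eS\leq2\int_\Phi\alpha_+^k\,ef,\qquad k=5,6.
\ee

Identify the affine hull of $\Phi$ with $\R^j$, on which $\tau$ has Hessian $-I$. Our inequalities are unchanged if we multiply $V$ by $c$, $\tau$ by $c^2$, $S_k$ by $c^{-2k}$, and rescale $f$ to keep its integral equal to $1$. We will choose a center $V_*\in F$ with $\tau(V_*)\geq\sqrt\eta/9$, and scale so that $\tau(V_*)=1/2$. Then $f$ is supported in $[-O(\sqrt\eta),0]$. Define the affine function
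\be\label{eq:xi}
\xi(V):=\tfrac12+\tau(V)+\tfrac12|V-V_*|^2=1+\nabla\tau(V_*)\cdot(V-V_*).
\ee
For $P\in\partial F$, at the point $V_*+r(P-V_*)$ we have
\be\label{eq:ray}
\tau=\tfrac12(1-r)^2+r(1-r)\xi(P)+r^2\tau(P).
\ee
In these coordinates $dV=r^{j-1}dr\,d\gamma(P)$, where $d\gamma$ is the area element of $\partial F$ times the distance from $V_*$ to the support hyperplane at $P$.

Only the rays through $Z$ meet $\Phi\cap\{\tau<0\}$. On them $|d\tau/dr|\geq\xi(P)\geq1/2$ for $r\geq1$. Furthermore, an affine function which is nonnegative at $V_*$ is at most $r$ times its value at $P$, for $r\geq1$. So if $e$ is affine, $\alpha$ is admissible, and $\alpha>0$ on $F$, then \eqref{eq:test} yields
\be\label{eq:cone}
\int_F\alpha^6eS\lesssim2\int_Z\frac{\alpha^6e}\xi\,d\gamma.
\ee
After multiplying $S$ by $1-O(\sqrt\eta)$, we may read $\lesssim$ as $\leq$ here.

\begin{lemma}\label{lem:2}
Let $\Phi\subset\R^2$ be a closed convex set with interior points and $\max_\Phi\tau\geq\sqrt\eta/3$. Let $e\geq0$ be affine on $\Phi$, and $S>0$ be any Borel function which satisfies \eqref{eq:test} for $k=6$. Then $\int_F\tau e\lesssim\int_Fe/S$.
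\end{lemma}

\begin{proof}
Let $V_*$ maximize $\tau e^{2/5}$ on $F$. Comparison with the midpoint of $V_*$ and the maximum point of $\tau$ gives $\tau(V_*)\geq2^{-7/5}\max\tau$. Normalize so that $e(V_*)=1$. By maximality, $e\leq1+5(1-\xi)$ on $\Phi$. In particular $\xi\leq6/5$, so $\alpha:=(1+2\xi)/3$ is admissible. Since $2/S+\alpha^6S/8\geq\alpha^3$, it suffices by \eqref{eq:cone} to show that
\be\label{eq:goal2}
\int_F e(\alpha^3-2\tau)\geq\frac14\int_Z\frac{\alpha^6e}\xi\,d\gamma.
\ee
We check this on each ray. Let $\xi$, $e$, $\tau$ now denote the values at $P$, and put $v:=\frac23(1-\xi)$. Then $-\frac2{15}\leq v\leq\frac13$, and $0\leq e\leq1+\frac{15}2v$. Along the ray $\alpha=1-vr$. By \eqref{eq:ray}, the ray contributes to the left side of \eqref{eq:goal2} the amount
\[
\Big(\frac{1-3v+3v^2}{20}-\frac{v^3}{30}\Big)+e\Big(\frac{1-3v+3v^2}5-\frac{v^3}6\Big)-\frac{1+4e}{10}\,\tau\ \geq\ \frac{1+4e}{20}\,(q-2\tau),
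\]
where $q:=1-3v+3v^2-v_+^3$. This is nonnegative, since $2\tau\leq2\xi-1=1-3v\leq q$ by \eqref{eq:xi}.

If $P\in Z$, we need $\xi q(1+4e)\geq5e(1-v)^6$. It is enough to take $e=1+\frac{15}2v$. Setting $b:=(1+\frac{15}2v)(1-v)^3$, the claim becomes $\xi(1+6v)q\geq b(1-v)^3$. We have
\[
\xi(1+6v)-b=\tfrac12v^2(21-43v+15v^2)\geq3v^2.
\]
For $v\geq0$ this finishes the proof, since $q=(1-v)^3$. For $v<0$ we have $b\leq\xi(1+6v)\leq1$ and $q\geq1$. So $b(1-v)^3=b(q+|v|^3)\leq q(b+3v^2)$, as needed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:faces}]
There are three cases.

\smallskip
\emph{Case $j=2$.} Here $d\leq5$, so $\mu_3=0$ and $c_d\leq1/2$. Thus \eqref{eq:faces} follows from \eqref{eq:mu1} and Lemma \ref{lem:2}.

\smallskip
\emph{Case $j=3$.} Here $d=4$, $\mu_3=0$, and $e$ is constant. Set $\beta:=\sqrt{6/S}$. This function is concave, and we extend it to $\partial\Phi$ by upper semicontinuity. By \eqref{eq:mu1} we need to show that $15\int_F\tau\lesssim3\int_F\beta^2$.

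Let $V_*$ maximize $\tau$. Then $\xi\leq1$ on $\Phi$, so $\alpha:=(2+\xi)/3$ is admissible. For $P\in\partial F$ put
\[
v:=\frac{1-\xi}3\in\Big[0,\frac16\Big],\qquad y:=\frac{1+3\xi}4=1-\frac94v.
\]
Along the ray $\alpha=1-vr$. Thus $15\int_0^1r^2\tau\,dr=y+3\tau(P)$ by \eqref{eq:ray}, and
\[
\bar\alpha:=3\int_0^1r^2\alpha^3dr=1-\tfrac94v+\tfrac95v^2-\tfrac12v^3\geq y.
\]
By \eqref{eq:cone}, it suffices to prove that $\int_{\partial F}I\,d\gamma\geq\int_Z(\alpha^6/\xi)\,d\gamma$, where
\[
I(P):=3\int_0^1r^2\Big(\beta^2+\frac{\alpha^6}{\beta^2}\Big)dr-y-3\tau(P)\ \geq\ 2\bar\alpha-y-3\tau(P).
\]
We split $\partial F$ into $Z$, the countably many two-dimensional faces of $F$, and the remainder $Y$.

On $Z$ we have $I\geq\alpha^6/\xi$ pointwise, because
\[
(1-3v)(2\bar\alpha-y)-(1-v)^6\geq v\big(\tfrac34-\tfrac{93}{20}v+\tfrac{41}5v^2-12v^3\big)\geq0
\]
for $0\leq v\leq1/6$. It remains to show that $I$ has nonnegative integral over $Y$ and over each two-dimensional face.

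Put the origin at $V_*$. Points of $Z$ then have norm at most $1$, by \eqref{eq:xi}. For $P_1,P_2,P_3\in Z$, the averages of $y$ and $\tau$ over the triangle which they span, with uniform barycentric coordinates, are
\[
\bar y=\frac58+\frac18\sum|P_i|^2,\qquad\bar\tau=\frac1{24}\sum_{i<k}|P_i-P_k|^2.
\]
Since $\bar\tau\leq\frac18\sum|P_i|^2\leq\frac38$, we always have $\bar y\geq\frac83\bar\tau$. If $P_2=P_3$, then $\bar y\geq3\bar\tau$, since $2|P_1-P_2|^2\leq5+|P_1|^2+2|P_2|^2$.

Approximate $F$ by polytopes with vertices in $Z$, and triangulate their boundaries. Passing to the limit, we see that $\gamma$ is an integral of uniform measures on possibly degenerate triangles, which have vertices in $Z$ and lie in support planes of $F$. A nondegenerate triangle lies in a two-dimensional face. An open chord either lies in such a face or misses all of them. So the restriction of $\gamma$ to $Y$ is an integral over triangles with exactly two distinct vertices. Hence $\int_YI\,d\gamma\geq\int_Y(y-3\tau)\,d\gamma\geq0$.

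Finally let $G$ be a two-dimensional face of $F$. On $G$ the measure $\gamma$ is a constant multiple of area. If $\tau\leq5/24$ on $G$, then $I\geq y-3\tau\geq0$ there, since $y\geq5/8$. Suppose otherwise. Let $\zeta$ be the distance from the plane $\Pi$ of $G$, which supports $\Phi$. If $\alpha'$ is an affine function which is admissible for $\Phi\cap\Pi$, then $\alpha'-l\zeta$ is admissible for $\Phi$ when $l$ is large. Insert it in \eqref{eq:test} with $k=5$, multiply by $6l$, and let $l\to\infty$. By Fatou's lemma we obtain \eqref{eq:test} on $\Phi\cap\Pi$, with $k=6$. Thus Lemma \ref{lem:2} gives $6\int_G\tau\lesssim\int_G\beta^2$. Triangulating $G$ gives $\int_Gy\geq\frac83\int_G\tau$.

Along each ray $\beta\geq r\beta(P)$, by concavity. We bound $\beta^2+\alpha^6/\beta^2$ below by $2\alpha^3$ for $r<2/3$, and by $\frac34\beta^2+\alpha^3$ for $r\geq2/3$. Since $\alpha$ is nonincreasing in $r$, this yields
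\[
I\geq\tfrac{211}{540}\beta(P)^2+\tfrac{35}{27}\bar\alpha-y-3\tau\geq\tfrac{211}{540}\beta(P)^2+\tfrac8{27}y-3\tau.
\]
As $\frac{211}{90}+\frac{64}{81}>3$, we conclude that $\int_GI\geq0$ when $\eta$ is small.

\smallskip
\emph{Case $j=1$.} We may take $F=[-1,1]$ and $\tau=(1-t^2)/2$. Write $e=e_0+e_1t+e_2t^2$. Then
\[
\int_Fe=2\Big(e_0+\frac{e_2}3\Big),\qquad\int_F\tau e=\frac23\Big(e_0+\frac{e_2}5\Big).
\]
By \eqref{eq:mu}, $e=aS_2\det U$, where $a\geq0$ is the density of $\varpi$, a polynomial of degree at most $6-d$. If $d=5$ or $6$, then $a(\pm t)\leq2^{6-d}a(0)$ and $U(t)+U(-t)\leq2U(0)$. So Lemma \ref{lem:algebra} gives
\be\label{eq:ends}
e(1)+e(-1)\leq4e(0),\qquad\text{that is,}\qquad e_2\leq e_0.
\ee

Suppose that $d\leq5$, so that $\mu_3=0$. By \eqref{eq:test} with $\alpha=1$, we have $\int_FeS\leq4(e_0+e_2)+O(\sqrt\eta)\int_Fe$. By the Cauchy-Schwarz inequality and \eqref{eq:mu1}, it suffices to show that
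\[
9(e_0+e_2/3)^2\geq12c_d\,(e_0+e_2)(e_0+e_2/5).
\]
For $d=4$ the difference of the two sides is $4e_0^2$. For $d=5$ it is $4e_0^2-(e_0+e_2)(e_0+e_2/5)$, which is nonnegative since $|e_2|\leq e_0$.

Now let $d=6$. Then $a$ and $\mu_3$ are constant. The test function $1/\det U$ gives $\int_FS\leq4$. By \eqref{eq:ends}, $e$ is a nonnegative combination of $(1\pm t)^2$ and $1-t^2$. The Cauchy-Schwarz inequality yields
\[
\int_F\frac{(1\pm t)^2}S\geq1=\frac54\int_F\tau(1\pm t)^2,\qquad
\int_F\frac{1-t^2}S\geq\frac{\pi^2}{16}=\frac{15\pi^2}{128}\int_F\tau(1-t^2).
\]
So $\int_F\tau\mu_2\leq\frac{128}{27\pi^2}\int_F\mu_1$ by \eqref{eq:mu1}. Furthermore $-\mu_3/S^2\leq\frac5{81}\mu_1$ by Lemma \ref{lem:algebra}, and $\int_FS^{-2}\geq1/2$ by H\"older's inequality. Since $\int_F\tau^2/2=2/15$, we obtain $-\int_F\tau^2\mu_3/2\leq\frac4{243}\int_F\mu_1$. Now \eqref{eq:faces} follows from $\frac{128}{27\pi^2}+\frac4{243}<0.497$.
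\end{proof}

\section{Proofs of Theorem \ref{thm:abp} and Corollary \ref{cor:MS}}\label{sec:abp}
If $(x,V)$ and $(y,W)$ lie in $\C$, then $\langle V,\log_xy\rangle+\langle W,\log_yx\rangle\leq0$. So the convex function $\dist(\exp_xsV,\exp_ysW)$ is nondecreasing for $s\geq0$. Hence $(x,V)$ is a locally Lipschitz function of $\exp_xV$. Thus $\C$ is rectifiable, and $\MA$ is locally finite.

\begin{proof}[Proof of Theorem \ref{thm:abp}]
Let $u$ be given by Proposition \ref{prop:balance}. By \eqref{eq:GBC}, and the uniform bounds on the masses of $\mu_k$ and $\lambda$,
\[
|\S^{n-1}|\leq\sigma(\Lambda)+\int_\Lambda\Big(\tau_+\mu_2-\frac{\tau_+^2}2\mu_3-\frac12f_1\mu_1\Big)+O(\eta).
\]
Faces on which $\tau<\sqrt\eta$ contribute at most $O(\sqrt\eta)$ to the integral. So do the others, by Proposition \ref{prop:faces}. Therefore $|\S^{n-1}|\leq\int_\C f\,d\MA+O(\sqrt\eta)$. Applying this to $\psi/\rho$, for $\rho>0$, gives
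\[
\liminf_{\eta\to0}\int_\C f\big(\tau(V/\rho)\big)\,d\MA\geq\rho^n|\S^{n-1}|.
\]
Let $\phi\geq0$ be continuous with compact support in $(0,\infty)$. As $\eta\to0$, the functions $\int\phi(\rho)f(\tau(V/\rho))\,d\rho/\rho$ converge uniformly to $\phi(|V|)$, with bounded supports. So integration against $\phi(\rho)\,d\rho/\rho$ and Fatou's lemma prove the theorem for such $\phi$. The general case follows, since both sides define Radon measures.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MS}]
We follow \cite{brendle}. We may assume that $\Sigma$ is connected, and scale $\varphi$ so that the left side of the inequality equals $k\int_\Sigma\varphi^{k/(k-1)}$. It then suffices to show that $\int_\Sigma\varphi^{k/(k-1)}\geq|B^k|$. Let $\psi\in C^2(\Sigma)$ solve
\[
\operatorname{div}(\varphi\nabla\psi)=k\varphi^{\frac k{k-1}}-\sqrt{|\nabla\varphi|^2+\varphi^2|H|^2},
\]
with outward normal derivative $1$ on $\partial\Sigma$. Take $X=\Sigma$, and let $(x,V)\in\C$ with $|V|<1$. The boundary condition forces $x\notin\partial\Sigma$. So $V=\nabla\psi+y$, where $y$ is normal to $\Sigma$, and $Q:=\nabla^2\psi-\langle\mathrm{II},y\rangle\geq0$. The equation and the Cauchy-Schwarz inequality give $\tr Q\leq k\varphi^{1/(k-1)}$. Hence $\MA=\det Q\,dy\,dx\leq\varphi^{k/(k-1)}dy\,dx$ on this set.

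If $n-k=1$, apply Theorem \ref{thm:abp} with $\phi(\rho)=(1-\rho^2)^{-1/2}$ on $[0,1)$, and $\phi=0$ elsewhere. This gives $\pi|B^k|\leq\pi\int_\Sigma\varphi^{k/(k-1)}$. If $n-k=2$, let $\phi$ be the indicator function of $(a,1)$. This gives $(1-a^n)|B^n|\leq\pi(1-a^2)\int_\Sigma\varphi^{k/(k-1)}$. Now let $a\to1$, and use $n|B^n|=2\pi|B^k|$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:mink}
Put $m:=n-1$, and let $C_0$ be the body bounded by $\Gamma$. For a nonempty compact convex set $C$, let $N(C)$ be its bundle of outward unit normals. We apply Section \ref{sec:gbc} to $u=3\dist(\cdot,C)$ on a large ball. The part of $\Lambda$ where $0<|V|<3$ is the cone over $N(C)$. Define measures $\omega_k\geq0$ on $N(C)$ by
\[
\Xi_{k+1}=t^k\,dt\,\omega_k,\qquad t:=|V|,
\]
and let $\M_k(C)$ be their masses. If $C$ is a smooth body, then $\omega_k$ is the area element times $\sigma_k(A)$, the $k$th elementary symmetric function of the principal curvatures.

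Integrals of continuous forms over $N(C)$ are continuous in $C$ for the Hausdorff distance. Furthermore, every $C$ is a limit of smooth convex bodies, obtained by smoothing $\dist(\cdot,C)$; see \cite[Sec. 4]{gs-total}. Theorem \ref{thm:abp}, with $X=C$ and $\psi=0$, gives
\be\label{eq:Gm}
\M_m(C)\geq|\S^m|.
\ee

Let $C$ minimize
\[
\mathcal D(C):=\M_1(C)-m|\S^m|^{1/m}\M_0(C)^{(m-1)/m}
\]
among the nonempty compact convex subsets of $C_0$. It suffices to treat the case $\mathcal D(C_0)\leq0$. If the minimum is zero, we take $C=C_0$. In either case $\mathcal D(C)\leq0$ and $\M_0(C)>0$. Rescale the metric so that
\be\label{eq:normal}
\M_0(C)=|\S^m|,\qquad\text{and hence}\qquad\M_1(C)\leq m|\S^m|.
\ee

First we check that $C$ has interior points. If not, then $C$ is a Lipschitz domain in a hypersurface, its relative interior is totally geodesic \cite{cheeger-gromoll}, and $\M_0(C)=2|C|$. Over almost every point of its relative boundary $\partial C$ the unit normals form a half circle. So $\M_1(C)\geq\pi|\partial C|$ by the coarea formula. Corollary \ref{cor:MS}, applied to approximations of the indicator function of $C$, gives $|\partial C|^m\geq m^m|B^m||C|^{m-1}$. But $|\S^m|/|B^m|<7<2(\pi/2)^m$ for $3\leq m\leq6$. Thus $\mathcal D(C)>0$, which is a contradiction.

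Next we derive a first variation inequality. Let $E$ be a vector field which is constant in normal coordinates at $x_0\in\partial C$, with $|E(x_0)|=1$. Say that $(E,r)$ is \emph{$\epsilon$-adapted} if $\langle E,\nu\rangle>\epsilon$ for all normals $\nu$ of $C$ at points of the closed ball $B_r(x_0)$.

\begin{lemma}\label{lem:variation}
For all $c,\epsilon>0$ there is $r_0>0$ with the following property. Let $(E,r)$ be $\epsilon$-adapted, with $r\leq r_0$. Let $w$ be a smooth function on $B_r(x_0)$ with $\nabla^2w\geq c$ and $|\nabla w|\leq3$. Suppose, for some $0<\delta<r$, that $w\leq\delta$ on $C$, and that $C\cap\{w\geq-\delta\}$ lies in the interior of the ball. Let $\chi$ be a smooth convex function which vanishes precisely on $(-\infty,-\delta]$. Then
\be\label{eq:EL}
\int\chi(w)\langle E,\nu\rangle\big(2\omega_2-(m-1)\omega_1\big)\leq0.
\ee
\end{lemma}

\begin{proof}
Let $\varphi\geq0$ be a smooth function supported in the ball which equals $\chi(w)$ near $C$. Set $\Upsilon_t(x):=x+t\varphi(x)E$, and $C_t:=\Upsilon_t^{-1}(C)$, for small $t>0$. Then $C_t\subset C$, since $-E$ points into $C$.

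We claim that $C_t$ is convex. Let $\gamma$ be a unit speed geodesic near $C$, and $b:=\varphi\circ\gamma$. The Christoffel symbols are $O(r)$ in the ball. So the covariant acceleration of $\Upsilon_t\circ\gamma$ is
\[
tb''E+O\big(tb+tr|b'|+t^2|b'|^2\big).
\]
We have $b''\geq c\chi'(w)$, $b\leq3\delta\chi'(w)$, and $|b'|\leq3\chi'(w)$. If $r_0$, and then $t$, are small, the acceleration therefore has nonnegative inner product with every unit vector $\nu$ satisfying $\langle E,\nu\rangle\geq\epsilon/2$. So, for any smooth convex body $C'$ close to $C$, the boundary of $\Upsilon_t^{-1}(C')$ has nonnegative second fundamental form. Hence $\Upsilon_t^{-1}(C')$ is convex \cite{alexander}, and the claim follows as $C'\to C$.

For smooth bodies moving with normal speed $v$, the derivatives of $\M_0$ and $\M_1$ are $\int v\,\omega_1$ and $\int v\,(2\omega_2-\Ric(\nu,\nu)\omega_0)$. These formulas hold for $C_t$, with $v=-\varphi\langle E,\nu\rangle$. Indeed $N(C_t)$ is the image of $N(C)$ under the lift of $\Upsilon_t^{-1}$ to the unit sphere bundle. So the derivatives are integrals over $N(C)$ of smooth forms, and pass to the limit of smooth approximations. By \eqref{eq:normal} and minimality, the derivative of $\M_1-(m-1)\M_0$ is nonnegative. Since $\Ric\leq0$, this gives \eqref{eq:EL}.
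\end{proof}

Call a face \emph{strict} if $U>0$ on its relative interior. By \eqref{eq:mu} and Lemma \ref{lem:poly}, the measure $\omega_m$ is concentrated on strict faces.

\begin{lemma}\label{lem:strict}
Almost every strict face, over a point $x\in\partial C$, has $d\geq n-2$. Furthermore, its conditional measures satisfy
\be\label{eq:ELx}
\int\langle E,\nu\rangle\big(2\omega_2-(m-1)\omega_1\big)_x\leq0
\ee
for every $E\in T_xM$ such that $\langle E,\cdot\rangle\geq0$ on the face.
\end{lemma}

\begin{proof}
Suppose that $U>0$ and $d\leq n-3$ at a unit normal $V$ at $x$. Fix an $\epsilon$-adapted field $E$ at $x$, which exists since $C$ has interior points. Let $q$ be the quadratic form which equals a small multiple of the metric on $T$, and $2L$ times the metric on $T^\perp$, where $L$ is large. Set $w:=\langle V,\log_x\cdot\rangle+q(\log_x\cdot)/2$. On a small ball, $w<0$ on $C\setminus\{x\}$, $|\nabla w|\leq2$, and $\nabla^2w$ is positive with three eigenvalues at least $L$. Choose $\delta$ and $\chi$ as in Lemma \ref{lem:variation}, and put $I_k:=\int\chi(w)\,\omega_k$. Then $I_0>0$, and $\epsilon I_2\leq(m-1)I_1$ by \eqref{eq:EL}.

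On the other hand, for a smooth convex hypersurface and a vector field $Y$, the divergence theorem and the Codazzi equation give
\[
\int\sigma_1\langle Y,\nu\rangle=\int\tr\nabla Y,\qquad
2\int\sigma_2\langle Y,\nu\rangle=\int\tr\big((\sigma_1-A)\nabla Y\big)+O\Big(\int|Y|\Big),
\]
where the traces are tangential. Take $Y=\chi(w)\nabla w$, so that $\nabla Y\geq\chi(w)\nabla^2w$. The trace of $\nabla^2w$ on any subspace of codimension at most two is at least $L$. Approximating $C$ by smooth bodies, we obtain $2I_1\geq LI_0$ and $4I_2\geq LI_1-O(I_0)$. For large $L$ this is a contradiction.

Next fix $c>0$, and an $\epsilon$-adapted pair $(E,r)$ at $x_0$, with $r$ small in terms of $c$ and $\epsilon$. Let $K\subset B_{r/2}(x_0)$ be a compact set of points $x\in\partial C$, each of which has a unit normal $V_x$ with
\[
\langle V_x,\log_xy\rangle\leq-c\dist^2(x,y)\quad\text{for all }y\in C\cap B_r(x_0).
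\]
The function $w_0:=\sup_{x\in K}\big(\langle V_x,\log_x\cdot\rangle+c\dist^2(x,\cdot)/2\big)$ vanishes on $K$, and is at most $-c\dist^2(\cdot,K)/2$ on $C\cap B_r(x_0)$. It is $2$-Lipschitz, with $\nabla^2w_0\geq c/2$ as a distribution. Mollify it to obtain $w$ with $\nabla^2w\geq c/3$ and $|w-w_0|\leq\delta^2$. Take $\chi=\chi_0(\cdot/\delta)$, where $\chi_0$ is fixed and $\chi_0(0)=1$. As $\delta\to0$, the functions $\chi(w)$ converge boundedly on $C$ to the indicator function of $K$. So \eqref{eq:EL} holds with this indicator in place of $\chi(w)$.

Thus \eqref{eq:ELx} holds for the given field $E$, at almost every $x$ which belongs to such a set $K$. Countably many choices of $(c,x_0,E,r)$ provide, for each strict face, a dense set of the directions which are positive on its unit normals. So the lemma follows by continuity.
\end{proof}

We now show that
\be\label{eq:pointwise}
\omega_m\leq\omega_1/m
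\ee
after integration over almost every face. We may assume that the face is strict. By Lemmas \ref{lem:poly} and \ref{lem:strict}, either $j=1$, or else $j=2$ and $d=m-1$.

If $j=1$, then \eqref{eq:ELx} says that $E_2\leq E_1$, where $E_k:=\omega_k/\binom mk$. By Newton's inequalities the ratios $E_k/E_{k-1}$ are nonincreasing in $k$. This remains true, by continuity, when one principal curvature is infinite. So $E_m\leq E_1$, which is \eqref{eq:pointwise}.

If $j=2$, the unit normals form an arc, with arclength parameter $\vartheta$. Set $h:=\tr U/(m-1)$. Lemma \ref{lem:poly}, applied to $\Xi_2$ and $\Xi_3$, shows that $h$ is affine on the face. Being homogeneous, it is linear. Up to a common constant factor,
\[
\omega_1=d\vartheta,\qquad\omega_2=(m-1)h\,d\vartheta,\qquad\omega_m=\det U\,d\vartheta\leq h^{m-1}d\vartheta.
\]
Taking $\langle E,\cdot\rangle=h$ in \eqref{eq:ELx} gives $\int h^2\leq\frac12\int h$. So the average of $h^2$ is at most $1/4$. Since $h$ is concave in $\vartheta$, the length of $\{h>s\}$ is a concave function of $s\in[0,\max h]$. Hence $\int h^2\geq\frac23\max h\int h$, which yields $\max h\leq3/4$. The average of $h^{m-1}$ is therefore at most $\frac14(\frac34)^{m-3}<\frac1m$. This proves \eqref{eq:pointwise}.

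Combining \eqref{eq:Gm}, \eqref{eq:pointwise} and \eqref{eq:normal}, we obtain
\[
|\S^m|\leq\M_m(C)\leq\M_1(C)/m\leq|\S^m|.
\]
So equality holds throughout, and $\mathcal D(C)=0$. This proves \eqref{eq:Mink}. Furthermore, if equality holds in \eqref{eq:Mink}, then $C=C_0$ by our choice of $C$, and $\det A=\sigma_1/m$ everywhere on $\Gamma$. So at each point either $A=0$, or else $A>0$ and all the ratios $E_k/E_{k-1}$ equal $1$. Since $m\geq3$, the second alternative means that $A=I$. By continuity $A\equiv I$.

Finally consider the inner parallel hypersurfaces $\Gamma_t$. As long as they are immersed with $A>0$, they are convex \cite{alexander}, and so satisfy \eqref{eq:Gm}. By the Riccati equation, the derivative of $\int_{\Gamma_t}\det A$ is $-\int_{\Gamma_t}\tr(A^{-1}J)\det A$, where $J:=-R(\cdot,\nu)\nu\geq0$. Since equality holds in \eqref{eq:Gm} at $t=0$, it follows that $J=0$. Thus $A=I/(1-t)$, and this persists for all $t<1$. Hence $\Gamma_t$ shrinks to a point as $t\to1$. So $C_0$ is the unit geodesic ball about that point, and its radial curvatures vanish. Therefore it is isometric to $B^n$. Conversely, Euclidean balls give equality, which completes the proof.

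\section{Notes}
\begin{note}
The bound $n\leq7$ is the limit of our proof of Theorem \ref{thm:abp}. Suppose that a face has $d=4$, contains the unit ball of $\R^j$, and carries a constant form $U$. As $\eta\to0$, its contribution to \eqref{eq:GBC} becomes proportional to
\[
1-\frac{S_1}j+\frac{S_2}{j(j+2)}.
\]
Equality $S_2=\frac5{12}S_1^2$ holds in Lemma \ref{lem:algebra} for the tensor with sectional curvatures $-\omega(X,Y)^2$, where $\omega$ is a K\"ahler form on $\R^4$. The last expression then equals $(1-S_1/6)^2$ for $j=3$, and is always positive for $j\geq4$. We do not know whether \eqref{eq:Mink} holds in all Cartan-Hadamard manifolds of dimension $n\geq8$.
\end{note}

\begin{note}
The restriction $n\leq7$ entered Section \ref{sec:mink} only through \eqref{eq:Gm} and the case where $C$ has no interior points. In that case, the isoperimetric inequality for $C$ follows in every dimension from the sharp filling inequality in proper $\mathrm{CAT}(0)$ spaces \cite{openai2}, and $|\S^m|/|B^m|<2(\pi/2)^m$ for all $m\geq3$. Thus, in every dimension $n\geq4$, \emph{if \eqref{eq:G} holds for all smooth convex hypersurfaces of $M$, then so does \eqref{eq:Mink}}, with the same equality case. By \cite{ghomi-nullity}, this applies to all Cartan-Hadamard manifolds with nullity index at least $n-3$.
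\end{note}

\begin{note}
Theorem \ref{thm:abp} contains the usual ABP maximum principle. Let $n\leq7$, $\Omega\subset M^n$ be a bounded domain, and $\psi\in C^2(\Omega)\cap C(\overline\Omega)$ be nonnegative on $\partial\Omega$. Suppose that $\psi(x_0)<0$, and that $\Omega$ lies in the ball of radius $r$ about $x_0$. Then contact points with $|V|<-\psi(x_0)/r$ lie over $\Omega$. Hence
\[
\int_{\{\nabla^2\psi\geq0\}}\det\nabla^2\psi\geq|B^n|\,\big(-\psi(x_0)/r\big)^n.
\]
\end{note}

\end{document}
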